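\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ul}{u_{\mathrm{lin}}}
\newcommand{\Sg}{\boldsymbol\Sigma}
\newcommand{\T}{\mathbf T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Log-supercritical NLS without symmetry]{Scattering for a logarithmically supercritical Schr\"odinger equation, and exponential bounds for the quintic equation, without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing energy-supercritical equation
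$iu_t+\Delta u=|u|^4u\log^\gamma(2+|u|^2)$ on $\R^3$ is globally well posed and scatters for all data in $\dot H^1\cap\dot H^k$, $k>3/2$, when $\gamma$ is less than a positive absolute constant. There is no symmetry or size assumption. For the defocusing quintic equation we bound the scattering norm by a single exponential of a power of the energy. For the focusing quintic equation we prove a quantitative form of the nonradial ground state theorem. The proofs use neither induction on energy nor concentration compactness. The main new tool is a Morawetz inequality with no centre, obtained from Serre's determinant inequality for positive tensors.
\end{abstract}

\maketitle

\section{Introduction}

We study
\begin{equation}\label{log}
iu_t+\Delta u=\mu|u|^4u\,\log^\gamma(2+|u|^2),\qquad u(0)=u_0,\qquad x\in\R^3,
\end{equation}
where $\gamma\ge0$, and $\mu=1$ (defocusing) or $\mu=-1$ (focusing). The equation is energy-critical for $\gamma=0$ and energy-supercritical for $\gamma>0$. Let $\dot H^1=\{f\in L^6:\nabla f\in L^2\}$ and $X^k=\dot H^1\cap\dot H^k$. A global solution \emph{scatters} in a space if $e^{-it\Delta}u(t)$ converges in that space as $t\to\pm\infty$. We write
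\[
W=(1+|x|^2/3)^{-1/2},\qquad S=\|\nabla W\|_2^2=\|W\|_6^6,\qquad E_c(f)=\tfrac12\|\nabla f\|_2^2-\tfrac16\|f\|_6^6 .
\]
Thus $E_c(W)=S/3$.

\subsection{Previous results}

\emph{The defocusing critical equation.} The radial case is due to Bourgain \cite{Bo}; see also Grillakis \cite{Gr}. For radial solutions of energy $E$, Tao \cite{TaoRad} bounded the scattering norm $\|u\|_{L^{10}_{t,x}}$ by an exponential of a power of $E$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} proved scattering for general data. Their induction on energy gives a bound of iterated tower type. The later proof of Killip and Vi\c san \cite{KV} uses compactness and gives no explicit bound.

\emph{The focusing critical equation.} Kenig and Merle \cite{KM} proved scattering below the ground state $W$ for radial data. The radial assumption was removed by Killip and Vi\c san \cite{KV5} in dimensions at least five and by Dodson \cite{Do} in dimension four. In dimension three it was removed recently by Su and Zhao \cite{SZ}; see also \cite{Th}. These proofs use concentration compactness.

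\emph{Supercritical equations.} Defocusing equations with suitable supercritical powers have smooth solutions that blow up. This was shown in \cite{MRRS} in some dimensions $d\ge5$, and in \cite{BCGS} in dimensions three, four and five. Tao \cite{TaoLog} showed that global regularity survives a logarithmic factor for the \emph{radial wave} equation. For the defocusing Schr\"odinger equation, the best results of this kind known to us are those of Roy \cite{Roy1,Roy2}. They require radial data and allow only a factor $\log^c\log(10+|u|^2)$ with $c$ small. For the focusing equation \eqref{log}, Roy \cite{Roy3} proved scattering for radial data satisfying
\begin{equation}\label{below}
E_c(u_0)\le(1-\delta)E_c(W),\qquad \|u_0\|_6<\|W\|_6 .
\end{equation}
There $\gamma$ must be small in terms of $\|u_0\|_{X^k}$ and exponentially small in $\delta^{-1/2}$. Given the first condition in \eqref{below}, the second is equivalent to $\|\nabla u_0\|_2<\|\nabla W\|_2$.

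\subsection{New results}

No symmetry is assumed in any of the following theorems.

\begin{theorem}\label{A}
There is an absolute constant $\gamma_0>0$ with the following property. Let $\mu=1$, $0<\gamma<\gamma_0$ and $k>3/2$. For every $u_0\in X^k$, the solution of \eqref{log} is global, belongs to $(L^{10}\cap L^\infty)(\R\times\R^3)$, and scatters in $X^k$.
\end{theorem}

This improves on \cite{Roy1} in two ways: it removes radial symmetry, and it replaces $\log\log$ by $\log$.

\begin{theorem}\label{B}
There is an absolute constant $C$ such that the following holds for $\gamma=0$ and $u_0\in\dot H^1$.
\begin{itemize}
\item[(a)] If $\mu=1$ and $E=\frac12\|\nabla u_0\|_2^2+\frac16\|u_0\|_6^6$, the solution is global and
\[
\|u\|_{L^{10}(\R\times\R^3)}\le\exp\big((2+E)^C\big).
\]
\item[(b)] If $\mu=-1$ and \eqref{below} holds with $0<\delta\le\frac12$, the solution is global and
\[
\|u\|_{L^{10}(\R\times\R^3)}\le\exp\exp(\delta^{-C}).
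\]
\end{itemize}
\end{theorem}

Finiteness of these norms is the content of \cite{CKSTT} and \cite{SZ}; the bounds are new. We use neither of those theorems, so we also obtain short new proofs of both.

\begin{theorem}\label{Cthm}
There are an absolute constant $C$ and, for each $k>3/2$, a constant $c_k>0$ with the following property. Let $\mu=-1$, let $u_0\in X^k$ satisfy \eqref{below} with $0<\delta\le\frac12$, and suppose that
\begin{equation}\label{gam}
0\le\gamma\le\frac{c_k\,\delta}{\delta^{-C}+\log\log(10+\|u_0\|_{X^k})}.
\end{equation}
Then the solution of \eqref{log} is global and scatters in $X^k$.
\end{theorem}

For dimension three and $k>3/2$, this removes the radial assumption from \cite{Roy3} and makes the dependence on $\delta$ polynomial. We do not treat the higher dimensions or the range $1<k\le3/2$ considered in \cite{Roy2,Roy3}. The constant $\gamma_0$ is effective but small, and we make no claim about $\gamma=1$.

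\subsection{The a priori estimate}

All three theorems follow from one estimate for
\begin{equation}\label{nls}
iu_t+\Delta u=F(u).
\end{equation}
Here $F:\C\to\C$ is $C^1$ in the real sense, $F(\R)\subset\R$, and $F(e^{i\theta}z)=e^{i\theta}F(z)$. Define the potential and the pressure by
\[
V(z)=\int_0^{|z|}F(s)\,ds,\qquad \Pi(z)=\bar zF(z)-2V(z).
\]
For $F=\pm|z|^4z$ we have $\Pi=\pm\frac23|z|^6$. For a unit vector $\omega$, let $\nabla_{\omega^\perp}=\nabla-\omega\,\partial_\omega$.

\begin{theorem}\label{main}
There is an absolute constant $C_0\ge1$ with the following property. Let $A\ge10$ and $I=[0,T]$. Let $u\in C(I;\dot H^1\cap L^\infty)$ solve \eqref{nls}, and suppose that
\begin{equation}\label{H}
|DF(z)|\le A|z|^4\quad(z\in\C),\qquad \sup_{t\in I}\|\nabla u(t)\|_2\le A .
\end{equation}
Assume one of the following.
\begin{itemize}
\item[(D)] $\Pi(z)\ge A^{-1}|z|^6$ for all $z$.
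\item[(F)] $\Pi(z)\ge-\frac23(1+A^{-1})|z|^6$ for all $z$, and $\|\nabla_{\omega^\perp}u(t)\|_2^2\le\frac23(1-4A^{-1})S$ for all $t\in I$ and all unit vectors $\omega$.
\end{itemize}
Put $\mathcal B=\exp(A^{C_0})$ in case \textup{(D)} and $\mathcal B=\exp\exp(A^{C_0})$ in case \textup{(F)}. Then
\[
\|u\|_{L^{10}(I\times\R^3)}\le\mathcal B,\qquad
\|u\|_{L^\infty(I\times\R^3)}\le\mathcal B\,\|e^{it\Delta}u(0)\|_{L^\infty(I\times\R^3)} .
\]
\end{theorem}

The second inequality is proved directly. Deducing an amplitude bound from the first by persistence of regularity would cost another exponential, and would allow only $\log\log$ in Theorem \ref{A}.

\subsection{The method}

Call $(t,N)$ a \emph{bubble} if the part of $u(t)$ at frequency $N$ has amplitude comparable to $N^{1/2}$. There are three steps.

\emph{High-frequency bubbles are rare} (Section \ref{sec:rare}). A bubble of frequency $N$ has width $N^{-1}$ and lasts for a time $N^{-2}$. So a bubble visits at most about $N^2$ cubes of side $N^{-1}$ in unit time, however it moves. On the other hand, by conservation of momentum the time integral of the stress tensor is almost divergence-free. Serre's inequality \cite{Se} prevents a positive definite tensor of this kind from concentrating on a set of dimension less than three. As Serre notes, the tensor of the Schr\"odinger equation is not positive. We show that the defect of positivity is negligible at most scales. The resulting estimate replaces the centred Morawetz inequality of the radial theory. In the focusing case we use the anisotropic form of the sharp Sobolev inequality, as Su and Zhao \cite{SZ} do.

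\emph{Gaps in the spectrum persist} (Section \ref{sec:barrier}). In the defocusing case, a gap whose energy is only polynomially small survives for an exponentially long time. The proof is a frequency-localized interaction Morawetz estimate in the tradition of \cite{CKSTT,KV}. We add the gradient of the low frequencies to the density. This controls the worst error term and removes the need to truncate the weight in space.

\emph{Chains of bubbles are short} (Section \ref{sec:chains}). Each bubble is joined by a chain of earlier bubbles to a concentration of the linear solution. By the first two steps, a chain can neither cross a gap nor outlive it. Pigeonholing in scales goes back to Bourgain \cite{Bo}, and the backward propagation of bubbles is modelled on Tao's work on the Navier--Stokes equations \cite{TaoNS}.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:chains}, $u$ is as in Theorem \ref{main} and $\ul(t)=e^{it\Delta}u(0)$. Note that $F(u)\in C(I;H^1)$. We use the Bernstein, dispersive and Strichartz inequalities freely, including the endpoint \cite{KT}.

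\subsection{Conventions}

We write $X\lesssim Y$ for $X\le CY$, and $X\la Y$ for $X\le A^CY$, where $C$ is absolute. Set
\begin{equation}\label{param}
B=A^{C_1},\qquad \eta=B^{-1/6},\qquad \ell=\lceil B^{200}\rceil .
\end{equation}
The constants in $\lesssim$ and $\la$ do not depend on $C_1$, and finitely many of them occur. We take the absolute constant $C_1$ so large that \emph{every factor hidden in $\la$ is at most $B^{1/100}$}, and that $B$ exceeds any absolute constant we need.

Fix a smooth radial $\varphi$ with $0\le\varphi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_{\le N}$ have symbol $\varphi(\xi/N)$, and put $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. Frequencies $L,M,N$ always lie in $2^{\mathbb Z}$. Define
\[
b_N(t)=N^{-1/2}\|P_Nu(t)\|_\infty,\qquad \eps_N(t)=N\|P_{>N}u(t)\|_2 .
\]
By Bernstein's inequality and Plancherel's theorem,
\begin{equation}\label{sq}
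b_N(t)\la1,\qquad \sum_N\eps_N(t)^2\la1 .
\end{equation}
Since $\|F(u)\|_{6/5}\la1$, the equation gives $\|\partial_tP_Nu\|_\infty\la N^{5/2}$. Hence
\begin{equation}\label{lip}
N^{-1/2}\|P_Nu(t)-P_Nu(s)\|_\infty\le\eta/8\qquad\text{if }|t-s|\le B^{-1}N^{-2}.
\end{equation}
The same holds for $\ul$.

The function $\lambda^{1/2}u(\lambda^2t,\lambda x)$ solves \eqref{nls} with nonlinearity $\lambda^{5/2}F(\lambda^{-1/2}z)$. This preserves \eqref{H}, (D) and (F). We may therefore rescale by powers of two. We may also translate and reverse time.

\subsection{Balance laws}

For a scalar or vector function $U$, put
\[
\rho=|U|^2,\qquad j=\im(\bar U\cdot\nabla U),\qquad \Sg_{mn}=2\re(\partial_m\bar U\cdot\partial_nU).
\]
The matrix $\Sg$ is positive semidefinite. Suppose $(i\partial_t+\Delta)U=G$ with $U,G\in C(I;H^1)$. The standard computation, justified by mollification, gives
\begin{equation}\label{gen}
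\partial_t\rho+2\dv j=2\im(\bar U\cdot G),\qquad
\partial_tj+\dv\Sg-\tfrac12\nabla\Delta\rho=\{G,U\},
\end{equation}
where $\{G,U\}=\re(\bar G\cdot\nabla U-\bar U\cdot\nabla G)$.

From now on,
\[
v=P_{>1}u,\qquad w=P_{\le1}u,\qquad \mathcal D=F(u)-F(w),\qquad \Psi(x)=(1+|x|)^{-4}.
\]
We have $\|v\|_2=\eps_1$ and $\|v\|_{H^1}+\|w\|_\infty+\|\nabla w\|_\infty\la1$. Also
\begin{equation}\label{D}
|\mathcal D|\la|v|^5+|v||w|^4,\qquad \|\nabla F(w)\|_2\la\|w\|_\infty^4 .
\end{equation}

\begin{lemma}\label{balance}
The densities of $U=v$ satisfy
\begin{equation}\label{bal}
\partial_t\rho+2\dv j=\sigma,\qquad
\partial_tj+\dv\Sg+\nabla\big(\Pi(v)+e\big)-\tfrac12\nabla\Delta\rho=f,
\end{equation}
where, at each time,
\begin{equation}\label{fine}
\|\sigma\|_1+\|e\|_1+\|f\|_1\la\int|v|^5\big(|w|+|\nabla w|+\Psi*|v|\big)\,dx+\|v\|_2\|w\|_\infty^4 .
\end{equation}
In particular,
\begin{equation}\label{crude}
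\|\sigma\|_1+\|e\|_1+\|f\|_1+\|\rho\|_1\la\eps_1^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The source is $P_{>1}F(u)=\mathcal D+\mathcal C$, where $\mathcal C=P_{>1}F(w)-P_{\le1}\mathcal D$. Let $\mathcal R=V(u)-V(w)-\re(\bar vF(w))$. The chain rule gives
\[
\nabla\mathcal R=\re\big(\bar{\mathcal D}\nabla v+\bar{\mathcal D}\nabla w-\bar v\nabla F(w)\big).
\]
Moreover,
\[
\{\mathcal D,v\}=2\re(\bar{\mathcal D}\nabla v)-\nabla\re(\bar v\mathcal D),\qquad
\{\mathcal C,v\}=\nabla\re(\bar v\mathcal C)-2\re(\bar v\nabla\mathcal C).
\]
Since $F(w)-\mathcal C=P_{\le1}F(u)$ and $\bar vF(v)$ is real, \eqref{gen} becomes \eqref{bal} with
\begin{align*}
\sigma&=2\im\big(\bar v(\mathcal D-F(v)+\mathcal C)\big),\\
e&=\re\big(\bar v(\mathcal D-F(v)-\mathcal C)\big)-2(\mathcal R-V(v)),\\
f&=2\re\big(\bar v\nabla P_{\le1}F(u)-\bar{\mathcal D}\nabla w\big).
\end{align*}
Considering the cases $|w|\le|v|$ and $|v|\le|w|$ separately, we find
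\[
|v||\mathcal D-F(v)|+|\mathcal R-V(v)|\la|v|^5|w|+|v|^2|w|^4 .
\]
These terms, and $\bar{\mathcal D}\nabla w$, obey \eqref{fine}. The kernels of $P_{\le1}$ and $\nabla P_{\le1}$ are $O(\Psi)$, so
\[
\int|v|\big(|\mathcal C|+|\nabla P_{\le1}F(u)|\big)\lesssim\int|\mathcal D|\,(\Psi*|v|)+\|v\|_2\|\nabla F(w)\|_2 .
\]
With \eqref{D} this proves \eqref{fine}. Finally, \eqref{crude} follows from $\|v\|_5^5\le\|v\|_2^{1/2}\|v\|_6^{9/2}$.
\end{proof}

\section{High-frequency concentration is rare}\label{sec:rare}

We use the following case of a theorem of Serre \cite[Theorem 2.3]{Se}. If $\T$ is a smooth, compactly supported field of symmetric positive semidefinite $3\times3$ matrices on $\R^3$, then
\begin{equation}\label{serre}
\big\|(\det\T)^{1/3}\big\|_{3/2}\lesssim\|\dv\T\|_1 .
\end{equation}

We also use the sharp Sobolev inequality $\|y\|_6^6\le S^{-2}\|\nabla y\|_2^6$ of Aubin and Talenti \cite{Au,Ta}. Dilating $y$ in the direction $\omega$ and optimizing the dilation factor gives
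\begin{equation}\label{aniso}
\|y\|_6^6\le\tfrac{27}{4}S^{-2}\,\|\partial_\omega y\|_2^2\,\|\nabla_{\omega^\perp}y\|_2^4 .
\end{equation}

In this section $\rho,j,\Sg$ are the densities of $v$. Let $\psi(x)=(4-|x|)_+$.

\begin{lemma}\label{pos}
There is a function $r(t,x)\ge0$ with $\|r(t)\|_1\la\eps_1(t)^{1/2}$ such that, as matrices,
\[
\psi*\big(\Sg+\Pi(v)\Id\big)+r\,\Id\ \ge\ A^{-1}(\psi*|v|^6)\,\Id .
\]
\end{lemma}

\begin{proof}
In case (D), take $r=0$. In case (F), fix $t$ and put $h=\eps_1(t)^{1/2}$. We may assume $h>0$. Let $c$ be a small absolute constant. If $h>c/A$, then $r=\psi*|v|^6$ works.

Suppose $h\le c/A$. Fix $x\in\R^3$ and a unit vector $\omega$. For $0<s<4$, let $0\le\chi\le1$ equal $1$ on $\{|y-x|\le s\}$, vanish on $\{|y-x|\ge s+h\}$, and satisfy $|\nabla\chi|\le h^{-1}$. Since $\|v\|_2=h^2$,
\[
\|\nabla_{\omega^\perp}(\chi v)\|_2^2\le\big(\|\nabla_{\omega^\perp}u\|_2+h\big)^2\le\tfrac23(1-3A^{-1})S .
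\]
Applying \eqref{aniso} to $\chi v$, we get
\[
\tfrac23(1+3A^{-1})\int_{|y-x|<s}|v|^6\le2\|\partial_\omega(\chi v)\|_2^2
\le2\int_{|y-x|<s+h}\Big(|\partial_\omega v|^2+\frac{2|v||\nabla v|}h+\frac{|v|^2}{h^2}\Big).
\]
Integrate over $0<s<4$, using
\[
\int_0^41_{|y|<s}\,ds=\psi(y),\qquad \int_0^41_{|y|<s+h}\,ds\le\psi(y)+h1_{|y|<5}.
\]
The result is $\frac23(1+3A^{-1})\,\psi*|v|^6\le\psi*(\omega\cdot\Sg\omega)+r$, where
\[
r=C\,1_{|y|<5}*\big(h|\nabla v|^2+h^{-1}|v||\nabla v|+h^{-2}|v|^2\big).
\]
This $r$ does not depend on $\omega$, and $\|r\|_1\la h$. Now add the lower bound on $\Pi$ from (F).
\end{proof}

For a dyadic cube $Q$ of side $N^{-1}$, let $Q^*$ be its $N^{-1}$-neighbourhood. The next lemma is the Morawetz inequality with no centre.

\begin{lemma}\label{mor}
Let $J\subset I$ be an interval and $\Lambda\ge2$ a power of two. Let $\mathcal Q$ be a family of dyadic cubes of side $N^{-1}$, at most $\Lambda^{5/2}$ of which lie in any one dyadic cube of side $\Lambda N^{-1}$. Then
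\[
\sum_{Q\in\mathcal Q}\int_J\int_{Q^*}|P_{>N}u|^6\,dx\,dt\ \la\ \Lambda^{5/6}\Big(\frac{|J|}\Lambda+N^{-2}+\int_J\eps_N(t)^{1/2}\,dt\Big).
\]
\end{lemma}

\begin{proof}
Rescale to $N=1$. Fix a smooth $\zeta\ge0$ of integral one supported in $\{|x|\le\frac14\}$. Define
\[
\T=\zeta*\int_J\Big[\psi*\big(\Sg+\Pi(v)\Id\big)+r\,\Id\Big]dt,\qquad p=\zeta*\psi*\int_J|v|^6\,dt .
\]
The field $\T$ is smooth, $\T\ge A^{-1}p\,\Id$, and $\|\T\|_1\la|J|$. If $J=[t_1,t_2]$, then \eqref{bal} gives
\[
\dv\T=\zeta*\psi*\Big(j(t_1)-j(t_2)+\int_J\big(f-\nabla e+\tfrac12\nabla\Delta\rho\big)dt\Big)+\nabla\zeta*\int_Jr\,dt .
\]
Put all derivatives on $\zeta$. By \eqref{crude}, Lemma \ref{pos} and $\|j\|_1\la1$,
\[
\|\dv\T\|_1\la1+\int_J\eps_1^{1/2}\,dt .
\]

For each dyadic cube $R$ of side $\Lambda$, choose a smooth $0\le\chi_R\le1$ that equals $1$ on $R$, is supported in the double of $R$, and has $|\nabla\chi_R|\lesssim\Lambda^{-1}$. Apply \eqref{serre} to $\chi_R\T$ and sum over $R$. The doubles have bounded overlap, so
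\[
\sum_R\|p\|_{L^{3/2}(R)}\lesssim A\big(\Lambda^{-1}\|\T\|_1+\|\dv\T\|_1\big).
\]
By H\"older's inequality in each $R$,
\[
\sum_{Q\in\mathcal Q}\int_Qp\le\Lambda^{5/6}\sum_R\|p\|_{L^{3/2}(R)} .
\]
Finally, $\zeta*\psi\ge1$ on $\{|x|\le1+\sqrt3\}$. Hence $p\ge\int_J\int_{Q^*}|v|^6$ at every point of $Q$.
\end{proof}

\begin{proposition}\label{rare}
Let $J\subset I$ be an interval with $|J|\in4^{\mathbb Z}$. Then
\[
\big|\{t\in J:\ b_M(t)\ge\eta/2\text{ for some }M\ge2^\ell|J|^{-1/2}\}\big|\le B^2\ell^{-1/30}|J| .
\]
\end{proposition}

\begin{proof}
Rescale to $|J|=1$. For an integer $K\ge\ell$, let $\Omega_K$ be the set of $t\in J$ such that $b_M(t)\ge\eta/2$ for some $M\in[2^K,2^{2K}]$. It suffices to prove
\begin{equation}\label{OK}
|\Omega_K|\la BK^{-1/30},
\end{equation}
and then to sum over $K=\ell,2\ell,4\ell,\dots$.

\emph{Step 1: an occupation measure.} By the Vitali covering lemma there are finitely many pairs $(t_i,M_i)$, with $t_i\in J$, $2^K\le M_i\le2^{2K}$ and $b_{M_i}(t_i)\ge\eta/2$, such that the intervals
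\[
J_i=\{t\in J:|t-t_i|\le B^{-1}M_i^{-2}\}
\]
are disjoint and $\sum_i|J_i|\gtrsim|\Omega_K|$. Since $M_i\ge2^\ell$, we have $|J_i|\ge B^{-1}M_i^{-2}\ge M_i^{-2.1}$. By \eqref{lip} there are points $x_i$ with
\[
|P_{M_i}u(t,x_i)|\ge\tfrac18\eta M_i^{1/2}\qquad(t\in J_i).
\]

Let $N\le M_i^{0.9}$. Then $P_{M_i}u=P_{M_i}P_{>N}u$. The kernel of $P_{M_i}$ has $L^{6/5}$ norm $O(M_i^{1/2})$, and its restriction to $\{|x|>N^{-1}\}$ has $L^{6/5}$ norm $O(M_i^{1/2}N/M_i)$. Also $AN/M_i\le A2^{-\ell/10}\le\eta^2$. So H\"older's inequality gives
\begin{equation}\label{conc}
\int_{|x-x_i|\le N^{-1}}|P_{>N}u(t,x)|^6\,dx\gtrsim\eta^6=B^{-1}\qquad(t\in J_i,\ N\le M_i^{0.9}).
\end{equation}
Let $\nu$ be the measure obtained by placing mass $|J_i|$ at $x_i$ for each $i$. Its total mass is at most $1$.

\emph{Step 2: heavy cubes.} Let $\Lambda$ be the power of two with $K^{1/5}\le\Lambda<2K^{1/5}$. For $n\ge1$, call a half-open dyadic cube $Q$ of side $\Lambda^{-n}$ \emph{heavy} if $\nu(Q)>\Lambda^{-5/2}\nu(R)$, where $R\supset Q$ is the dyadic cube of side $\Lambda^{1-n}$. Each such $R$ contains at most $\Lambda^{5/2}$ heavy cubes of side $\Lambda^{-n}$.

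Let $\mathcal I_n$ be the set of $i$ such that $\Lambda^n\le M_i^{0.9}$ and $x_i$ lies in a heavy cube of side $\Lambda^{-n}$. The $J_i$ are disjoint, so \eqref{conc} and Lemma \ref{mor} with $N=\Lambda^n$ give
\begin{equation}\label{onescale}
\sum_{i\in\mathcal I_n}|J_i|\la B\Big(\Lambda^{-1/6}+\Lambda^{5/6}\int_J\eps_{\Lambda^n}(t)^{1/2}\,dt\Big).
\end{equation}

\emph{Step 3: each $i$ lies in many $\mathcal I_n$.} Put $n_*=2K/\log_2\Lambda\ge K^{4/5}$ and $m_i=\log_\Lambda M_i$. Then $n_*/2\le m_i\le n_*$. Consider the cubes containing $x_i$ of sides $\Lambda^{-n}$, $1\le n\le0.9m_i$, and suppose that $q$ of them are not heavy. The smallest of all these cubes has $\nu$-measure at most $\Lambda^{-5q/2}$, and at least $|J_i|\ge\Lambda^{-2.1m_i}$. Therefore $q\le0.84m_i$. So $i$ belongs to $\mathcal I_n$ for at least $0.06m_i-1\ge n_*/40$ values of $n\le n_*$.

By \eqref{sq} and H\"older's inequality, $\sum_{1\le n\le n_*}\eps_{\Lambda^n}(t)^{1/2}\la n_*^{3/4}$. Summing \eqref{onescale} over $1\le n\le n_*$ and dividing by $n_*$, we obtain
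\[
\sum_i|J_i|\la B\big(\Lambda^{-1/6}+\Lambda^{5/6}n_*^{-1/4}\big)\lesssim BK^{-1/30}.
\]
This is \eqref{OK}.
\end{proof}

\section{Gaps in the spectrum persist}\label{sec:barrier}

Put $\Gamma=\ell^{12}$ in case (D) and $\Gamma=2^{21\ell}$ in case (F).

\begin{proposition}\label{barrier}
Let $t_0\in I$. For all but at most $\Gamma$ frequencies $L$,
\begin{equation}\label{gap}
\eps_L(t)\le2\ell^{-5}\qquad\text{for all }t\in I\text{ with }|t-t_0|\le4^\ell L^{-2}.
\end{equation}
\end{proposition}

In both cases of the proof we put
\[
\alpha=\ell^{-5},\qquad\kappa=2^{-10\ell},\qquad\text{so that}\qquad 4^\ell\kappa^{1/2}\le\alpha^3 .
\]
We take $t_0=0$ and, by time reversal, consider only $t\ge0$.

\begin{proof}[Proof in case \textup{(F)}]
By \eqref{sq}, $\sum_LL^2\|P_{>\kappa L}u(0)\|_2^2\la\kappa^{-2}$. So $L\|P_{>\kappa L}u(0)\|_2\le\alpha$ with at most $\Gamma$ exceptions. Take a nonexceptional $L$ and rescale it to $1$. The rescaled form of \eqref{crude} gives
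\[
\Big|\frac d{dt}\|P_{>\kappa}u\|_2^2\Big|\la\big(\kappa\|P_{>\kappa}u\|_2\big)^{1/2}.
\]
Since $4^\ell\kappa^{1/2}\le\alpha^3$, a continuity argument gives $\eps_1(t)\le\|P_{>\kappa}u(t)\|_2\le2\alpha$ for $t\le4^\ell$.
\end{proof}

\begin{proof}[Proof in case \textup{(D)}]
By Plancherel's theorem,
\[
\sum_L\Big(\eps_L(0)^2+\|\nabla(P_{\le L}-P_{\le\kappa L})u(0)\|_2^2\Big)\la\ell .
\]
So at most $\Gamma$ summands exceed $\alpha^2$. Take any other $L$ and rescale it to $1$. Put
\[
\widetilde P=P_{\le1}-P_{\le\kappa},\qquad w_1=\widetilde Pu,\qquad U=(v,\nabla w_1).
\]
Then $U$ takes values in $\C^4$, $\|U(0)\|_2\le\alpha$, and $\|U(t)\|_{H^1}\la1$. We shall show that $\|U(t)\|_2\le2\alpha$ for $t\le4^\ell$. Define
\[
\Phi=|x|^{-1}*|U|^2,\qquad Y(t)=\int\big(|U|^4+|v|^6\Phi\big)dx,\qquad Z(t)=\|\nabla w_1(t)\|_3^4 .
\]

\emph{Step 1: the low frequencies.} For any kernel $\mathsf k$, the Cauchy--Schwarz inequality gives
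\[
|\mathsf k|*|U|\le\big\||x|^{1/2}\mathsf k\big\|_2\,\Phi^{1/2}.
\]
Since $\nabla w_1=P_{\le2}\nabla w_1$, it follows that
\begin{equation}\label{low1}
|\nabla w_1|+|\nabla^2w_1|\lesssim\Psi*|U|\lesssim\Phi^{1/2}.
\end{equation}
Next, $w_1=\sum_{\kappa\le M\le2}P_Mw_1$ is a sum of $O(\ell)$ terms. The term $P_Mw_1$ is the convolution of $\nabla w_1$ with $M^2\mathsf k_0(Mx)$, for a fixed vector-valued Schwartz function $\mathsf k_0$. The norms $\||x|^{1/2}\cdot\|_2$ and $\|\cdot\|_{3/2}$ of this kernel do not depend on $M$. Therefore
\begin{equation}\label{low2}
|w_1|\lesssim\ell\,\Phi^{1/2},\qquad\|w_1\|_\infty^4\lesssim\ell^4Z .
\end{equation}
By Bernstein's inequality, the rest of $w$ satisfies
\begin{equation}\label{low3}
\|w-w_1\|_\infty+\|\nabla(w-w_1)\|_\infty\la\kappa^{1/2}.
\end{equation}

\emph{Step 2: the balance laws for $U$.} The reason for including $\nabla w_1$ in $U$ is that \eqref{low2} can be combined with
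\begin{equation}\label{key}
\int|v|^5\Phi^{1/2}\le\Big(\int|v|^4\Big)^{1/2}\Big(\int|v|^6\Phi\Big)^{1/2}\le Y .
\end{equation}
By \eqref{low1}--\eqref{key}, the right side of \eqref{fine} is $\la\mathcal E$, where
\[
\mathcal E(t)=\ell^4\big(Y(t)+Z(t)+\kappa^{1/2}\big).
\]

The component $\nabla w_1$ has source $G=\nabla\widetilde P\mathcal D+\nabla\widetilde PF(w)$. The kernels of $\nabla\widetilde P$ and $\nabla^2\widetilde P$ are $O(\Psi)$ uniformly in $\kappa$, and $\Psi*\Psi\lesssim\Psi$. By \eqref{low1}, the right sides of \eqref{gen} for this component have $L^1$ norm at most a constant times
\[
\int(\Psi*|U|)\big(|G|+|\nabla G|\big)\lesssim\int|\mathcal D|\,(\Psi*|U|)+\|U\|_2\|\nabla F(w)\|_2\la\mathcal E .
\]
Add the laws for the two components. We find that the densities $\rho,j,\Sg$ of $U$ satisfy \eqref{bal}, with new errors obeying
\begin{equation}\label{err}
\|\sigma\|_1+\|e\|_1+\|f\|_1\la\mathcal E .
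\end{equation}

\emph{Step 3: the interaction Morawetz inequality.} This computation follows \cite{CKSTT}. For $\theta>0$, let $a(x)=(\theta^2+|x|^2)^{1/2}$ and
\[
\mathcal M(t)=\iint\rho(y)\,\nabla a(x-y)\cdot j(x)\,dx\,dy .
\]
All derivatives of $a$ of positive order are bounded. Evaluating them at $x-y$, we get from \eqref{bal}
\begin{align*}
\mathcal M'={}&\iint\sum_{m,n}\partial_m\partial_na\,\big(\rho(y)\Sg_{mn}(x)-2j_m(x)j_n(y)\big)-\frac12\iint\Delta^2a\,\rho(x)\rho(y)\\
&+\iint\Delta a\,\rho(y)\big(\Pi(v)+e\big)(x)+\iint\nabla a\cdot\big(\rho(y)f(x)+\sigma(y)j(x)\big).
\end{align*}
The first integral is nonnegative. To see this, symmetrize in $x$ and $y$, and use the convexity of $a$ together with
\[
\rho(y)|\partial_\omega U(x)|^2+\rho(x)|\partial_\omega U(y)|^2\ge2\,(\omega\cdot j(x))\,(\omega\cdot j(y)).
\]
We have $|\nabla a|\le1$ and $0\le\Delta a\le3/|x|$. As $\theta\to0$, $\Delta a\to2/|x|$, and $-\Delta^2a=15\theta^4a^{-7}$ is an approximate identity of mass $8\pi$. Hardy's inequality gives $\|\Phi\|_\infty\le2\|U\|_2\|\nabla U\|_2$. Hence
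\[
\|\Phi\|_\infty+\|j\|_1+\|\rho\|_1\la\|U\|_2,\qquad|\mathcal M|\la\|U\|_2^3 .
\]
Integrate in time, let $\theta\to0$, and use (D) and \eqref{err}. For $[0,\tau]\subset I$ we obtain
\begin{equation}\label{im}
\int_0^\tau Y\,dt\la\sup_{[0,\tau]}\|U\|_2^3+\sup_{[0,\tau]}\|U\|_2\int_0^\tau\mathcal E\,dt .
\end{equation}

\emph{Step 4: the bootstrap.} Suppose that $\tau\le4^\ell$ and
\begin{equation}\label{boot}
\sup_{[0,\tau]}\|U\|_2\le2\alpha,\qquad\int_0^\tau Z\,dt\le\alpha^3 .
\end{equation}
Put $\mathcal Y=\int_0^\tau Y\,dt<\infty$. Then $\int_0^\tau\mathcal E\lesssim\ell^4(\mathcal Y+\alpha^3)$. Since $\alpha\ell^4=\ell^{-1}$, \eqref{im} gives $\mathcal Y\la\alpha^3+\ell^{-1}\mathcal Y$. Therefore
\[
\mathcal Y\la\alpha^3,\qquad\int_0^\tau\mathcal E\,dt\la\ell^{-1}\alpha^2 .
\]
The mass law and \eqref{err} now give $\|U(t)\|_2^2\le2\alpha^2$ on $[0,\tau]$.

To estimate $Z$, split $\mathcal D=\mathcal D_1+\mathcal D_2$ with $|\mathcal D_1|\la|v|^5$ and $|\mathcal D_2|\la|v||w|^4$. Then
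\[
\|\nabla\widetilde P\mathcal D_1\|_{6/5}\la\|v\|_5^5\le\|v\|_4^2\|v\|_6^3\la Y^{1/2},\qquad
\|\nabla\widetilde P(\mathcal D_2+F(w))\|_2\la\|w\|_\infty^4\la\mathcal E .
\]
The Strichartz inequality with source in $L^2_tL^{6/5}_x+L^1_tL^2_x$ yields
\[
\|\nabla w_1\|_{L^4([0,\tau];L^3)}\la\alpha+\mathcal Y^{1/2}+\int_0^\tau\mathcal E\,dt\la\alpha .
\]
Thus $\int_0^\tau Z\la\alpha^4$, and so $\int_0^\tau Z\le\alpha^3/2$. Both bounds in \eqref{boot} have improved. By continuity they hold for every $\tau\in I\cap[0,4^\ell]$. Since $\eps_1\le\|U\|_2$, this proves \eqref{gap}.
\end{proof}

\section{Chains of bubbles and the proof of Theorem \ref{main}}\label{sec:chains}

A pair $(t,N)$ with $t\in I$ is a \emph{bubble} if $b_N(t)\ge\eta$. A bubble is a \emph{root} if $N^{-1/2}\|P_N\ul(t)\|_\infty\ge\eta/2$. A \emph{chain} is a finite sequence of bubbles $(t_i,N_i)$, $0\le i\le n$, such that the times are monotone and
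\begin{equation}\label{chain}
B^{-1}\le N_{i+1}/N_i\le B,\qquad|t_{i+1}-t_i|\le B^3\max(N_i,N_{i+1})^{-2}.
\end{equation}
The reverse of a chain is a chain.

\begin{lemma}\label{parent}
Every bubble is joined to a root by a chain.
\end{lemma}

\begin{proof}
We claim that if a bubble $(t,N)$ is not a root, then there is a bubble $(s,M)$ with
\[
B^{-1}\le M/N\le B,\qquad B^{-1}\le N^2(t-s)\le B .
\]
Such a step satisfies \eqref{chain}. Since $u$ is bounded, the frequencies of bubbles are bounded above, so these time steps are bounded below. Iterating the claim therefore leads to a root in finitely many steps.

To prove the claim, rescale to $N=1$ and suppose that there is no such $(s,M)$. Duhamel's formula and the dispersive estimate give
\begin{equation}\label{duh}
\eta/2\le\|P_1(u-\ul)(t)\|_\infty\lesssim\int_0^t(1+t-s)^{-3/2}\|P_1F(u(s))\|_1\,ds .
\end{equation}
By \eqref{D}, and by interpolation of each $P_Mu$ between $L^2$ and $L^\infty$,
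\begin{align*}
\|P_1F(u)\|_1&\lesssim\|\mathcal D\|_1+\|\nabla F(w)\|_1\la\|v\|_5^5+\|w\|_8^4\\
&\la\Big(\sum_{M>1}M^{-1/10}b_M^{3/5}\Big)^5+\Big(\sum_{M\le1}M^{1/8}b_M^{3/4}\Big)^4 .
\end{align*}
This is $\la1$ at every time. If $B^{-1}\le t-s\le B$, then $b_M(s)<\eta$ for $B^{-1}\le M\le B$, and the bound improves to $\la\eta^3+B^{-1/2}$. The remaining times contribute $\la B^{-1}+B^{-1/2}$ to \eqref{duh}. Since $B^{-1/2}=\eta^3$, we get $\eta\la\eta^3$. This contradicts the choice of $C_1$.
\end{proof}

Put $\mathcal H=4^{\ell+\Gamma+2}$. By \eqref{param}, any fixed power of $\mathcal H$ is at most $\mathcal B$ if the absolute constant $C_0$ is large enough. This holds in both cases (D) and (F).

\begin{lemma}\label{short}
Every chain satisfies $\mathcal H^{-1}\le N_n/N_0\le\mathcal H$ and $|t_n-t_0|\le\mathcal HN_0^{-2}$.
\end{lemma}

\begin{proof}
By Proposition \ref{barrier}, some $L\in[2^{-\Gamma-2}N_0,N_0/4]$ satisfies \eqref{gap}. Use the symmetries to make $L=1$, $t_0=0$, and the times nondecreasing. Let $J=[0,4^\ell]$. For $t\in I\cap J$ and $4\le M\le4B$, Bernstein's inequality gives
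\[
b_M(t)\lesssim M\eps_1(t)\lesssim B\ell^{-5}.
\]
So there are no bubbles in this range. Now $N_0\ge4$, and each step changes the frequency by a factor of at most $B$. By induction, $N_i>4B$ whenever $t_i\in J$.

Suppose the chain leaves $J$, and let $t_m$ be its last time in $J$. Then $J\subset I$. By \eqref{chain}, $t_{m+1}-t_m\le B$, so $t_m\ge|J|/2$. For $i<m$, the initial segment of $[t_i,t_{i+1}]$ of relative length $B^{-4}$ has length at most $B^{-1}N_i^{-2}$. By \eqref{lip}, $b_{N_i}\ge\eta/2$ on this segment. Since $N_i\ge1=2^\ell|J|^{-1/2}$, Proposition \ref{rare} gives
\[
\tfrac12B^{-4}\le B^2\ell^{-1/30}.
\]
This is false because $\ell\ge B^{200}$.

So the chain stays in $J$. In the original variables, $N_n\ge L\ge N_0/\mathcal H$ and $|t_n-t_0|\le4^\ell L^{-2}\le\mathcal HN_0^{-2}$. Applying this to the reversed chain gives $N_0\ge N_n/\mathcal H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
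Spacetime norms are taken over $I\times\R^3$ unless indicated.

\emph{The amplitude bound.} Let $\Theta=\|u\|_{L^\infty_{t,x}}$ and $\beta=\|\ul\|_{L^\infty_{t,x}}$. We may assume $0<\beta<\infty$, since $u(0)=0$ implies $u=0$. Every root has frequency $\lesssim\eta^{-2}\beta^2$. By Lemmas \ref{parent} and \ref{short}, every bubble has frequency at most $N_*:=\mathcal HB\beta^2$. Hence, for every frequency $L$,
\[
\|P_{\le L}u\|_{L^\infty_{t,x}}\la N_*^{1/2}+\eta L^{1/2}.
\]
For the high frequencies we use
\[
\|e^{is\Delta}P_Ny\|_\infty\lesssim N^{27/10}(1+N^2|s|)^{-6/5}\|P_Ny\|_{10/9},
\]
which follows from Bernstein's inequality and the $L^{10/9}\to L^{10}$ dispersive estimate. Also
\[
\|P_NF(u)\|_{10/9}\lesssim N^{-1}\|\nabla F(u)\|_{10/9}\la N^{-1}\|u\|_{10}^4\la N^{-1}\Theta^{8/5}.
\]
So Duhamel's formula gives $\|P_N(u-\ul)\|_{L^\infty_{t,x}}\la N^{-3/10}\Theta^{8/5}$. Summing over $N>L$, we find
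\[
\Theta\la N_*^{1/2}+\eta L^{1/2}+\beta+L^{-3/10}\Theta^{8/5}.
\]
Choose $L$ comparable to $\Theta^2/\eta$. Then $\Theta\la N_*^{1/2}+\eta^{3/10}\Theta$. Since $\eta^{3/10}=B^{-1/20}$, the last term can be absorbed. Thus $\Theta\le\mathcal H\beta$.

\emph{The spacetime bound.} The Bernstein and Strichartz inequalities give
\[
\sum_N\int_\R\|P_N\ul(t)\|_\infty^4\,dt\lesssim\sum_NN^4\|P_Nu(0)\|_2^4\la1 .
\]
For each $N$, select a maximal $N^{-2}$-separated set of times $t$ for which $(t,N)$ is a root. By \eqref{lip} for $\ul$, the selected roots make disjoint contributions $\gtrsim\eta^4/B$ to the sum above. So there are at most $B^2$ selected roots in all.

By Lemmas \ref{parent} and \ref{short}, for every bubble $(t,N)$ there is a selected root $(t',N')$ with
\[
\mathcal H^{-1}\le N/N'\le\mathcal H,\qquad|t-t'|\le(\mathcal H+1)(N')^{-2}.
\]
Let $I_N=\{t\in I:b_N(t)\ge\eta\}$. It follows that $N^2|I_N|\le\mathcal H^4$, and that $I_N$ is nonempty for at most $\mathcal H$ values of $N$. Split
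\[
u=u^\sharp+u^\flat,\qquad u^\sharp=\sum_N1_{I_N}(t)P_Nu .
\]
Since $\|P_Nu(t)\|_{10}^{10}\la N^2$, we have $\|u^\sharp\|_{L^{10}_{t,x}}\le\mathcal H^2$.

Let $\mathfrak m$ be the Hardy--Littlewood maximal function of $|\nabla u(t)|$. Then $|P_Nu|\lesssim N^{-1}\mathfrak m$, so
\[
|u^\flat|\lesssim\sum_N\min\big(\eta N^{1/2},N^{-1}\mathfrak m\big)\lesssim\eta^{2/3}\mathfrak m^{1/3}.
\]
Put $\mathcal X=\|u\|_{L^{10}_{t,x}}^{10}$, which is finite. The maximal theorem gives
\[
\mathcal X\lesssim\mathcal H^{20}+\eta^{20/3}\|\nabla u\|_{L^{10/3}_{t,x}}^{10/3}.
\]
The last norm is finite because $\nabla F(u)\in L^1_tL^2_x$. Divide $I$ into $\la1+\mathcal X$ intervals, on each of which $A\|u\|_{L^{10}_{t,x}}^4$ is less than a small absolute constant. On each of them, the Strichartz inequality with source in $L^{10/7}_{t,x}$ gives $\|\nabla u\|_{L^{10/3}_{t,x}}\lesssim A$. Therefore
\[
\mathcal X\la\mathcal H^{20}+\eta^{20/3}(1+\mathcal X).
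\]
Absorbing the last term gives $\mathcal X\le\mathcal H^{21}$.
\end{proof}

\section{Proofs of Theorems \ref{A}, \ref{B} and \ref{Cthm}}

Let $0\le\gamma\le1$, $g(s)=\log^\gamma(2+s^2)$, and $F(z)=\mu|z|^4z\,g(|z|)$. By time reversal it suffices to consider $t\ge0$.

\subsection{Local theory}

For $k>3/2$, the space $X^k$ is an algebra and $\|y\|_\infty\le C_k\|y\|_{X^k}$. The function $F$ is smooth and vanishes to fifth order at $0$, so it is Lipschitz on bounded subsets of $X^k$. Moser's composition estimate, applied to $\lambda^{-5}F(\lambda\,\cdot)$ with $\lambda=\|y\|_\infty$, gives
\begin{equation}\label{moser}
\|F(y)\|_{X^k}\le C(k,\Theta)\|y\|_\infty^4\|y\|_{X^k}\qquad\text{if }\|y\|_\infty\le\Theta .
\end{equation}
Hence each $u_0\in X^k$ has a unique maximal solution $u\in C([0,T_+);X^k)$, and $T_+=\infty$ if $u$ is bounded. The energy $E=\frac12\|\nabla u\|_2^2+\int V(u)$ is conserved.

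Suppose $u\in(L^{10}\cap L^\infty)([0,\infty)\times\R^3)$ and $\nabla u\in L^\infty_tL^2_x$. The subdivision argument at the end of Section \ref{sec:chains} gives $\nabla F(u)\in L^{10/7}_{t,x}$. We then use the Strichartz inequality
\[
\|u\|_{L^4_tL^\infty_x}\lesssim\|\nabla u_0\|_2+\|\nabla F(u)\|_{L^{10/7}_{t,x}}
\]
of \cite[Section 3]{CKSTT}. By \eqref{moser} and Gronwall's inequality, $u\in L^\infty_tX^k$ and $F(u)\in L^1_tX^k$. So $u$ scatters in $X^k$. It therefore suffices to verify the hypotheses of Theorem \ref{main} on each $[0,T]\subset[0,T_+)$, with $A$ bounded independently of $T$.

\subsection{Truncation}

Fix a smooth, concave, nondecreasing $\vartheta:[0,\infty)\to[0,2]$ with $\vartheta(s)=s$ for $s\le1$. For $\Theta\ge1$, put
\[
g_\Theta(s)=g\big(\Theta\,\vartheta(s/\Theta)\big),\qquad F_\Theta(z)=\mu|z|^4z\,g_\Theta(|z|).
\]
Then $F_\Theta(z)=F(z)$ for $|z|\le\Theta$. Since $0\le sg'\le3g$ and $0\le s\vartheta'\le\vartheta$, we have $0\le sg_\Theta'\le3g_\Theta$. Writing $\Pi_\Theta$ for the pressure of $F_\Theta$, we get
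\begin{equation}\label{trunc}
|DF_\Theta(z)|\le8g(2\Theta)|z|^4,\qquad
\tfrac23g(0)|z|^6\le\mu\Pi_\Theta(z)\le\big(g(2\Theta)-\tfrac13g(0)\big)|z|^6 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
Take $\gamma_0=1/C_0$. For $T<T_+$, let $\Theta=\max(1,\|u\|_{L^\infty([0,T]\times\R^3)})$. On $[0,T]$, $u$ solves \eqref{nls} with nonlinearity $F_\Theta$. By \eqref{trunc}, conditions \eqref{H} and (D) hold with
\[
A=10+\sqrt{2E}+8g(2\Theta).
\]
Theorem \ref{main} gives
\[
\log\Theta\le\Big(10+\sqrt{2E}+8\log^\gamma(2+4\Theta^2)\Big)^{C_0}+\log\big(1+C_k\|u_0\|_{X^k}\big).
\]
Since $\gamma C_0<1$, this bounds $\Theta$, and hence $A$, independently of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
Put
\[
A=8\delta^{-1}+\sqrt S,\qquad\mathcal B=\exp\exp(A^{C_0}),\qquad\Theta=2\mathcal B\big(1+C_k\|u_0\|_{X^k}\big).
\]
For suitable $C$ and $c_k$, condition \eqref{gam} implies $\gamma\le1$ and $|g-1|\le(2A)^{-1}$ on $[0,2\Theta]$. By \eqref{trunc}, $F_\Theta$ then satisfies the conditions on the nonlinearity in \eqref{H} and (F).

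Suppose that $|u|\le\Theta$ on $[0,T]\times\R^3$. Write $p(t)=\|u(t)\|_6^6$. Then $|E-E_c(u(t))|\le p(t)/(12A)$. So at every time with $p(t)\le S$,
\begin{equation}\label{trap}
E_c(u(t))\le\big(1-\delta+(2A)^{-1}\big)S/3\le(1-\delta/2)S/3 .
\end{equation}
If $p(t)=S$, the sharp Sobolev inequality would give $E_c(u(t))\ge S/3$. Since $p(0)<S$, it follows that $p<S$ and \eqref{trap} hold throughout $[0,T]$. In particular, $\|\nabla u\|_2^2=2E_c(u)+p/3\le S$.

Fix $t$ and $\omega$, and put $a=\|\partial_\omega u\|_2^2$ and $b=\|\nabla_{\omega^\perp}u\|_2^2$. We claim that $a\ge p/3$. Otherwise $\theta=3a/p$ lies in $(0,1)$, and \eqref{aniso} gives $b\ge\frac23S\theta^{-1/2}$. By the arithmetic--geometric mean inequality,
\[
2E_c(u)=b-(1-\theta)\frac p3\ge\frac S3\big(2\theta^{-1/2}+\theta-1\big)\ge\frac{2S}3,
\]
which contradicts \eqref{trap}. This proves the claim, and so
\[
b\le2E_c(u)\le\tfrac23(1-\delta/2)S\le\tfrac23(1-4A^{-1})S .
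\]
Thus \eqref{H} and (F) hold on $[0,T]$, and Theorem \ref{main} gives $|u|\le\Theta/2$ there. By continuity, this argument applies to every $T<T_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
First let $u_0\in X^2$. The last two proofs apply with $\gamma=0$. They give both bounds, with $A=18+\sqrt{2E}$ in (a) and $A=8\delta^{-1}+\sqrt S$ in (b).

For $u_0\in\dot H^1$ we use the critical local theory \cite{CW}, \cite[Section 2]{KM}. The solution depends continuously on the data in $L^{10}_{t,x}$ on compact subintervals of its lifespan. It is global and scatters if its $L^{10}_{t,x}$ norm over the lifespan is finite. Approximate $u_0$ in $\dot H^1$ by data in $X^2$. These eventually have energy at most $E+1$ in (a), and satisfy \eqref{below} with $\delta/2$ in (b). The bounds pass to the limit after enlarging $C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} T. Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. 11 (1976), 573--598.

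\bibitem{Bo} J. Bourgain, \emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc. 12 (1999), 145--171.

\bibitem{BCGS} K. Buck, A. Carballeira, J. G\'omez-Serrano and J. Shi, \emph{Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five}, arXiv:2609.23685.

\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. 14 (1990), 807--836.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008), 767--865.

\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the focusing, cubic Schr\"odinger equation in dimension $d=4$}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 139--180.

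\bibitem{Gr} M. Grillakis, \emph{On nonlinear Schr\"odinger equations}, Comm. Partial Differential Equations 25 (2000), 1827--1844.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006), 645--675.

\bibitem{KV5} R. Killip and M. Vi\c san, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. 132 (2010), 361--424.

\bibitem{KV} R. Killip and M. Vi\c san, \emph{Global well-posedness and scattering for the defocusing quintic NLS in three dimensions}, Anal. PDE 5 (2012), 855--885.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. 227 (2022), 247--413.

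\bibitem{Roy1} T. Roy, \emph{Scattering above energy norm of solutions of a loglog energy-supercritical Schr\"odinger equation with radial data}, J. Differential Equations 250 (2011), 292--319.

\bibitem{Roy2} T. Roy, \emph{On Jensen-type inequalities for nonsmooth radial scattering solutions of a loglog energy-supercritical Schr\"odinger equation}, arXiv:1709.01333.

\bibitem{Roy3} T. Roy, \emph{Scattering above energy norm of a focusing size-dependent log energy-supercritical Schr\"odinger equation with radial data below ground state}, arXiv:1701.02689.

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234; arXiv:1705.00331.

\bibitem{SZ} Q. Su and Z. Zhao, \emph{Scattering below the ground state for the three-dimensional focusing energy-critical NLS}, arXiv:2609.30228.

\bibitem{Ta} G. Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976), 353--372.

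\bibitem{TaoRad} T. Tao, \emph{Global well-posedness and scattering for the higher-dimensional energy-critical nonlinear Schr\"odinger equation for radial data}, New York J. Math. 11 (2005), 57--80.

\bibitem{TaoLog} T. Tao, \emph{Global regularity for a logarithmically supercritical defocusing nonlinear wave equation for spherically symmetric data}, J. Hyperbolic Differ. Equ. 4 (2007), 259--265.

\bibitem{TaoNS} T. Tao, \emph{Quantitative bounds for critically bounded solutions to the Navier--Stokes equations}, arXiv:1908.04958.

\bibitem{Th} \emph{Threshold scattering for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation}, preprint, arXiv:2610.10658.

\end{thebibliography}

\end{document}
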